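\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ib}{\mathbb I}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Cov}{\operatorname{Cov}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{assume}{Assumption}

\begin{document}

\title{Proving the Simplex Bound for Coverings of High-Dimensional Spheres\\ Using Copositive Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study coverings of the unit sphere in $\RR^d$ by $N$ equal caps. The simplex bound conjecture, which goes back to Coxeter, Few and Rogers, asserts that no covering is thinner than the covering of a regular spherical simplex by the caps at its vertices. We prove the conjecture for all $N\ge 2d$ and all radii, once $d$ exceeds an absolute constant. Over all dimensions, at most finitely many pairs $(d,N)$ with $N\ge 2d$ remain undecided. We express the covering condition as a family of copositive constraints on Gram matrices, and test each constraint against one completely positive matrix of rank one. A stability analysis of the resulting inequality shows that the regular simplex uniquely minimizes the ratio of angle sum to volume. As an application, we bound from below the number of facets of a polytope that lies between two concentric homothetic ellipsoids.
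\end{abstract}

\section{Introduction}

The subject of this paper is the \emph{sphere covering problem} \cite{boroczky,fejestoth}: ``Given $0<\varphi<\pi/2$, how many caps of angular radius $\varphi$ are needed to cover the unit sphere $S^{d-1}\subset\RR^d$?'' We take $d\ge3$ and work mainly in the following range.

\begin{assume}\label{assum}
The radius satisfies $0<\varphi\le\arccos(1/\sqrt d)$.
\end{assume}

\noindent The upper endpoint is the covering radius of the $2d$ vertices of the regular cross-polytope. We show in Section~\ref{sec:app} that the assumption costs nothing for coverings with at least $2d$ caps.

Consider a regular spherical simplex of circumradius $\varphi$. Let $\mathrm{ang}(\varphi)$ be its solid angle at a vertex, as a fraction of the full angle, and let $\mathrm{vol}(\varphi)$ be its volume, as a fraction of the sphere. If copies of this simplex tiled the sphere, the tiling would have
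\[
N_d(\varphi)=d\cdot\mathrm{ang}(\varphi)/\mathrm{vol}(\varphi)
\]
vertices. The \emph{simplex bound conjecture} says that every covering by $N$ caps of radius $\varphi$ satisfies
\begin{equation}\label{eq:SB}
N\ge N_d(\varphi).\tag{$\mathcal{SB}$}
\end{equation}
Multiplying by the measure of one cap gives the usual formulation in terms of density. The conjecture is implicit in \cite{cfr} and appears as Conjecture~6.7.3 in \cite{boroczky}. It also serves as a benchmark for orientation sampling in crystallography \cite{larsen}.

Several cases and analogues are classical. Fejes T\'oth \cite{fejestoth} proves \eqref{eq:SB} on $S^2$. Coxeter, Few and Rogers \cite{cfr} prove the Euclidean analogue in every dimension, and B\"or\"oczky \cite{packing} proves the spherical analogue for packings. The Euclidean proof rests on the fact that the ratio of angle sum to volume is a convex function of the squared edge lengths. On the sphere, the same computation produces a quotient of two convex functions, and the argument stops.

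For higher-dimensional spheres, Dalla et al.\ \cite{dalla} show that the cross-polytope is optimal when $d=4$, and Borodachov \cite{borodachov} shows that it is optimal among antipodal configurations for every $d$. B\"or\"oczky and Wintsche \cite{bw} treat small numbers of caps and construct coverings of density $O(d\log d)$. Jones and McPartlon \cite{jones} give lower bounds on the density for large caps and review what is known for very small ones. Recent work \cite{mulgund,capconj} establishes extremal properties of the regular configuration of $d+1$ points. To our knowledge, no published result gives \eqref{eq:SB} throughout the range of Assumption~\ref{assum} in any dimension $d\ge4$.

Our reformulation resembles the result of Mittal and Hanasusanto \cite{mh} that an ellipsoid contains a convex set exactly when a certain matrix is copositive. Caps centered at $u_1,\dots,u_N$ cover the sphere exactly when the ball of radius $1/\cos\varphi$ contains the polytope $\{x:u_i^\top x\le1\ \forall i\}$. In \cite{mh}, copositivity is used to certify a containment. We use the dual side, where a completely positive matrix refutes one. We combine this with the angle count of \cite{cfr} and with standard inequalities for log-concave measures.

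The paper makes three contributions.
\begin{enumerate}[1)]
\item We reduce \eqref{eq:SB} to a minimization problem with a copositive constraint. From a rank-one test matrix we derive a lower bound for this problem that is valid in every dimension.
\item We prove that the regular simplex is the unique minimizer for all $d\ge d_0$, with a stability estimate. The threshold $d_0$ does not depend on the radius.
\item We deduce \eqref{eq:SB} for all $d\ge d_0$ and all $N\ge2d$, and determine the case of equality.
\end{enumerate}
We do not settle the conjecture completely. We do not compute $d_0$, and we do not treat coverings by fewer than $2d$ caps whose radius violates Assumption~\ref{assum}.

Section~\ref{sec:reform} contains the reformulation, and Section~\ref{sec:rankone} the rank-one bound. Section~\ref{sec:high} proves that the regular simplex is optimal. Section~\ref{sec:app} draws the consequences for coverings and polytopes, and Section~\ref{sec:conc} concludes. The appendices contain one-variable estimates and an argument for small caps in fixed dimension.

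\subsection{Preliminaries}

\paragraph{Notation} We write $\one$ for the all-ones vector, $\Ib$ for the identity matrix, $J=\one\one^\top$ and $\Pi=\Ib-J/d$. The Euclidean, operator and Frobenius norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$. We define $n$, $q\ge0$ and $\lambda\ge0$ by
\[
n=d-1,\qquad \cos^2\varphi=\frac{q+1/d}{1+q},\qquad \lambda=qn .
\]
The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ hide absolute constants. When they occur in a hypothesis, the constants in the conclusion may depend on those in the hypothesis. The symbol $o(\cdot)$ refers to $d\to\infty$ and is uniform in all other parameters, including $\lambda$.

\paragraph{Copositive Matrices} A symmetric matrix $C$ is copositive if $y^\top Cy\ge0$ for all $y\ge0$. Equivalently, $C$ has a nonnegative inner product with every completely positive matrix, that is, with every sum of matrices $yy^\top$ with $y\ge0$.

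\paragraph{Log-Concave Measures} We use the following known facts, in which $\KL$ denotes relative entropy.
\begin{enumerate}[(F1)]
\item Let $\nu$ be a log-concave probability measure and $f$ a polynomial of degree at most two. If $\nu(|f|\le L)\ge\eta>0$, then $\|f\|_{L^k(\nu)}\le K(k,\eta)L$ for every $k\ge1$ \cite{cw}.
\item Let $\nu$ have density $e^{-V}$ on a convex subset of an affine space, with $\nabla^2V\succeq\Ib/\sigma^2$. Then $\KL(\nu'\|\nu)\le\frac{\sigma^2}2\,\EE_{\nu'}|\nabla\log(d\nu'/d\nu)|^2$ \cite{be,bl}.
\item Every event $A$ satisfies $\nu'(A)\log(1/\nu(A))\le\KL(\nu'\|\nu)+\log2$.
\item Marginals of log-concave measures are log-concave. If $X$ has a log-concave density $f$ on $[0,\infty)$, then $f(0)\,\EE X\le1$, $\EE X^2\le2(\EE X)^2$ and $\Pr(X\ge\EE X)\ge1/e$. If $f$ is nonincreasing, then $f(0)\,\EE X\ge1/2$.
\end{enumerate}

\section{Copositive Reformulation}\label{sec:reform}

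Let $U$ be an invertible matrix whose unit columns $u_1,\dots,u_d$ are the vertices of a spherical simplex. Define $G$, $B$ and $C$ by
\[
G=(1+q)U^\top U=\Ib+qJ+B,\qquad C=(1+q)\big(U^\top U-\cos^2\!\varphi\,J\big)=\Pi+B .
\]
The matrix $B$ has zero diagonal, and it vanishes exactly for the regular simplex of circumradius $\varphi$. The ratio of the normalized angle sum to the normalized volume is
\begin{equation}\label{eq:R}
R(B)=\sum_{j=1}^d\int_{\{t_i\ge0\ \forall i\ne j\}}e^{-t^\top Gt/2}\,dt\ \bigg/\int_{\RR^d_+}e^{-t^\top Gt/2}\,dt .
\end{equation}
Indeed, the volume is the standard Gaussian measure of the cone $U\RR^d_+$, and the angle at $u_j$ is that of the wedge $U\RR^d_++\RR u_j$. In particular, $R(0)=N_d(\varphi)$.

\begin{theorem}\label{thm:reform}
Let $\mathcal K$ be the convex hull of $N$ unit vectors, with the origin in its interior. Triangulate its boundary without adding vertices. The caps of radius $\varphi$ at these vectors cover the sphere if and only if the matrix $C_T$ of every simplex $T$ is copositive. In that case every $C_T$ is positive semidefinite, and
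\begin{equation}\label{eq:count}
N\ge\sum_T\mathrm{vol}(T)\,R(B_T),\qquad\sum_T\mathrm{vol}(T)=1 .
\end{equation}
\end{theorem}

The centers of a covering always have the origin in the interior of their convex hull. Hence \eqref{eq:SB} follows if $B=0$ solves the problem
\begin{equation}\label{eq:P}
\begin{array}{cl}
\text{minimize}&R(B)\\
\text{subject to}&B=B^\top,\quad B_{jj}=0\ \ \forall j,\quad \Pi+B\succeq0,\quad \Ib+qJ+B\succ0 .
\end{array}\tag{$\mathcal P$}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:reform}]
The caps cover the sphere exactly when $\mathcal K$ contains the ball of radius $\cos\varphi$. This means that $|Uy|\ge\cos\varphi\cdot\one^\top y$ for every boundary simplex and every $y\ge0$, which is copositivity of $C_T$. The affine hull of $T$ supports $\mathcal K$, so it also avoids the open ball. Thus $C_T\succeq0$.

The cones over the simplices tile $\RR^d$, which gives the equality in \eqref{eq:count}. Fix a vertex $u$. If $x$ is interior to the wedge of $T$ at $u$, then $x+\tau u$ is interior to the cone over $T$ for all large $\tau$. The wedges at $u$ therefore have disjoint interiors, and the angles at $u$ add up to at most one. Summing over $u$ gives the inequality.
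\end{proof}

\section{A Lower Bound from a Rank-One Test Matrix}\label{sec:rankone}

Let $B$ be feasible in \eqref{eq:P}. Let $\nu_B$ be the probability measure on $\RR_+^d$ with density proportional to
\[
\exp\big(-t^\top Gt/(2+2\lambda)\big),
\]
write $\EE_B$ for its expectation, and set $m=\EE_Bt$. We will test the constraint on $C$ against $mm^\top$. The vector $g=\sqrt{(1+q)/(1+\lambda)}\,Ut$ is a standard Gaussian vector conditioned to lie in the cone. Hence $x=g/|g|$ is uniform on the spherical simplex and independent of $|g|$.

Extend the arc from $u_j$ through $x$ until it meets the opposite facet, and let $c_j$ be the cosine of its total length. For $c=\cos\Theta\in(-1,1)$, define $I(\Theta)=\int_0^\Theta\sin^{n-1}\theta\,d\theta$ and
\[
\psi(c)=\frac{I(\pi)}{I(\Theta)},\qquad
b(c)=\int_0^\Theta\cos\theta\,\frac{\sin^{n-1}\theta}{I(\Theta)}\,d\theta,\qquad
\mu(c)=\int_0^\Theta\frac{\sin(\Theta-\theta)}{\sin\Theta}\,\frac{\sin^{n-1}\theta}{I(\Theta)}\,d\theta .
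\]
Polar coordinates centered at $u_j$ give
\begin{equation}\label{eq:polar}
R(B)=\sum_j\EE_B\psi(c_j),\qquad b_j:=\EE_B\,u_j^\top x=\EE_Bb(c_j),\qquad\mu_j:=\EE_B(U^{-1}x)_j=\EE_B\mu(c_j).
\end{equation}
Up to factors that do not depend on $B$ or $j$, we have $\mu_j=m_j$ and $b_j=(Gm)_j$. Let $\bar b$ and $\bar\mu$ be the values of $b_j$ and $\mu_j$ at $B=0$. Then $\bar b=d\bar\mu\cos^2\varphi$.

Fix a reference point $c_*\in(-1,1)$ and a scale $\beta>0$. Put $\gamma=\beta/\bar b$ and
\[
\tilde b(c)=\frac{b(c)-b(c_*)}\beta,\qquad
\Lambda(c)=\frac{\psi(c)}{\psi(c_*)}-1-\kappa_1\tilde b(c),\qquad
\Gamma(c)=\frac{\mu(c)-\mu(c_*)}{\gamma\bar\mu}+\kappa_2\tilde b(c),
\]
where $\kappa_1$ and $\kappa_2$ are chosen so that $\Lambda'(c_*)=\Gamma'(c_*)=0$. For $F\in\{\Lambda,\Gamma\}$, let $\Delta F_j$ be $\EE_BF(c_j)$ minus the value of the same quantity at $B=0$.

\begin{theorem}\label{thm:rankone}
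Let $\kappa=\kappa_1/(1+\kappa_2)$ and $\chi_j=\max\{2-b_j/\bar b,\,0\}\in[0,2]$. Every feasible $B$ satisfies
\begin{equation}\label{eq:master}
\frac{R(B)-R(0)}{\psi(c_*)}\ \ge\ \frac{\kappa\,m^\top Cm}{(1+\lambda)\gamma}+\sum_j\big(\Delta\Lambda_j+\kappa\chi_j\,\Delta\Gamma_j\big).
\end{equation}
\end{theorem}

The proof uses two lemmas.

\begin{lemma}\label{lem:convex}
The function $b$ is positive and increasing. As functions of $b$, both $\psi$ and $\mu$ are convex, $\psi$ is increasing, and $\mu$ is decreasing. Hence $\kappa_1,\kappa_2>0$, and $\Lambda$ and $\Gamma$ are nonnegative convex functions of $\tilde b$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:scalar}.
\end{proof}

\begin{lemma}\label{lem:product}
Let $P=(\EE|g|)^{-2}\asymp1/d$. Then $\mu_jb_j\le P$ for all $j$, and $P/2\le\bar\mu\bar b\le P$.
\end{lemma}
\begin{proof}
The variable $(U^{-1}g)_j$ has a log-concave density $f$ on $[0,\infty)$ and mean $\mu_j\EE|g|$. Integrating the $j$-th partial derivative of the joint density of $U^{-1}g$ over the orthant gives $f(0)=\EE\,u_j^\top g=b_j\EE|g|$. At $B=0$ the matrix $G$ has nonnegative entries, so $f$ is nonincreasing. Now apply (F4).
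\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rankone}]
Write $b_j/\bar b=1+\gamma\alpha_j$. The definitions of $\Lambda$ and $\Gamma$ give
\begin{equation}\label{eq:dev}
\frac{R(B)-R(0)}{\psi(c_*)}=\sum_j(\Delta\Lambda_j+\kappa_1\alpha_j),\qquad
\frac{\mu_j}{\bar\mu}=1+\gamma(\Delta\Gamma_j-\kappa_2\alpha_j).
\end{equation}
Pairing $C$ with $mm^\top$, and bounding a square from below by its tangent at $d\bar\mu$, we obtain
\begin{equation}\label{eq:pair}
\frac{P\,m^\top Cm}{1+\lambda}=\sum_j\mu_jb_j-\cos^2\!\varphi\,\Big(\sum_j\mu_j\Big)^2
\le\bar\mu\bar b\sum_j\Big[\frac{\mu_j}{\bar\mu}\Big(\frac{b_j}{\bar b}-2\Big)+1\Big].
\end{equation}
We claim that the $j$-th bracket is at most $\gamma\big((1+\kappa_2)\alpha_j-\chi_j\Delta\Gamma_j\big)$. If $b_j\le2\bar b$, then $\chi_j=1-\gamma\alpha_j$, and by \eqref{eq:dev} the bracket equals this bound minus $\kappa_2\gamma^2\alpha_j^2$. If $y=b_j/\bar b>2$, then $\chi_j=0$ and $\alpha_j>0$. Lemma~\ref{lem:product} gives $\mu_j/\bar\mu\le2/y<1$, so the bracket is at most $y-1=\gamma\alpha_j$. This proves the claim.

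Since $m^\top Cm\ge0$ and $\bar\mu\bar b\le P$, it follows that
\[
(1+\kappa_2)\sum_j\alpha_j\ge\frac{m^\top Cm}{(1+\lambda)\gamma}+\sum_j\chi_j\Delta\Gamma_j .
\]
Substituting this into \eqref{eq:dev} completes the proof.
\end{proof}

\begin{remark}
If $q=0$, the regular simplex has $c_j\equiv0$. With $c_*=0$, every term on the right of \eqref{eq:master} is then nonnegative. If $q>0$, the variables $c_j$ fluctuate even in the regular simplex. The remaining task is to show that an irregular simplex cannot profit by suppressing these fluctuations.
\end{remark}

\section{Optimality of the Regular Simplex in High Dimensions}\label{sec:high}

For feasible $B$, we measure the distance from the regular simplex by $\delta\ge0$, where
\[
\delta^2=\|B\|_F^2+|B\one|^2+S,\qquad S=\one^\top B\one=\one^\top C\one\ge0 .
\]

\begin{theorem}\label{thm:main}
There are absolute constants $d_0$ and $\eta_0>0$ with the following property. If $d\ge d_0$ and Assumption~\ref{assum} holds, then every feasible $B$ in \eqref{eq:P} satisfies
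\[
R(B)\ge R(0)\Big(1+\frac{\eta_0}d\min\{\delta^2,1\}\Big).
\]
\end{theorem}

We first describe the regular simplex and choose $c_*$ and $\beta$. We then show that a near-minimizer has $\delta\lesssim1$. Finally, we show that such a matrix gains a multiple of $\delta^2$ in \eqref{eq:master} and loses only $o(\delta^2)$. Throughout this section $d$ is large, and
\[
s=\one^\top t,\qquad\eps=Bt,\qquad Q=t^\top Bt,\qquad W=Q/(2+2\lambda).
\]

\subsection{The Regular Simplex}

\begin{lemma}\label{lem:iid}
There is a product measure $\pi$ with identical log-concave marginals of mean $a\asymp1$ such that $d\nu_0/d\pi\lesssim1$. Moreover, $\EE_0t_1\asymp1$.
\end{lemma}
\begin{proof}
Let $a(z)$ be the mean of the density proportional to $\exp(-y^2/(2+2\lambda)-zy)$ on $[0,\infty)$. It is continuous and decreasing, so some $z\ge0$ satisfies $z=qd\,a(z)/(1+\lambda)$. Let $\pi$ be the corresponding product measure. From $a\le\sqrt{1+\lambda}$ and $az\le1$ we get $a^2\le2$.

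The density $d\nu_0/d\pi$ is proportional to $e^{-V}$, where $V=q(s-da)^2/(2+2\lambda)\ge0$. Since $\EE_\pi V\lesssim1$, Jensen's inequality gives $d\nu_0/d\pi\le\exp(\EE_\pi V)\lesssim1$. Next, $\EE|g|^2=d$ yields
\[
d(1+\lambda)=\EE_0(|t|^2+qs^2)\lesssim\EE_\pi(|t|^2+qs^2)\lesssim a^2d(1+\lambda),
\]
so $a\gtrsim1$. Finally, $|\EE_0t_1-a|\lesssim\EE_\pi|s/d-a|\lesssim d^{-1/2}$.
\end{proof}

Let $a_2=\EE_\pi t_1^2$ and $p_*=a_2/a^2\in[1,2]$. If $t^j$ denotes $t$ with its $j$-th entry replaced by zero, then
\begin{equation}\label{eq:cj}
c_j=\frac{(Gt^j)_j}{\sqrt{(1+q)\,(t^j)^\top Gt^j}}=c(e_j,\,p_j+w_j),\qquad\text{where}\quad c(e,v)=\frac{\lambda+e}{\sqrt{(n+\lambda)(\lambda+v)}}
\end{equation}
and
\[
e_j=\frac{n\,\eps_j}{s-t_j},\qquad p_j=\frac{n(|t|^2-t_j^2)}{(s-t_j)^2}\in[1,n],\qquad w_j=\frac{n(Q-2t_j\eps_j)}{(s-t_j)^2}.
\]
The variable $p_j$ does not involve $B$. The variables $e_j$ and $w_j$ are linear in $B$, and both are at most $n\max_{i,l}|B_{il}|$ in absolute value. From now on we take
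\[
c_*=c(0,p_*),\qquad\beta=\frac1{\sqrt{(1+\lambda)(n+\lambda)}},\qquad\xi=\frac{c-c_*}\beta,
\]
and we abbreviate $F(c(e,v))$ to $F(e,v)$. This scaling makes the following estimates uniform in $\lambda$.

\begin{lemma}\label{lem:scalar}
Let $F\in\{\Lambda,\Gamma\}$.
\begin{enumerate}[(a)]
\item We have $\kappa_1\asymp1$, $\kappa_2\lesssim1$ and $\gamma\asymp1/(1+\lambda)$.
\item We have $\Lambda\gtrsim\min\{\tilde b^2,|\tilde b|\}$ and $\Lambda\gtrsim\min\{\xi^2,1\}$. If $\Lambda(c)+\Gamma(c)\lesssim1$, then $|\xi|\lesssim1$.
\item The function $F(e,v)$ and its derivatives up to order two are $O(d^2)$ for $|e|\le1/4$ and $1/2\le v\le d$. They are $O(1)$ in a neighborhood of $(0,p_*)$ of absolute size. Both $F$ and $\nabla F$ vanish at $(0,p_*)$.
\item There is an absolute constant $\eta_\Lambda>0$ such that, with $\eta_\Gamma=0$,
\[
F(e,p+w)\ge F(0,p)+\nabla F(0,p)\cdot(e,w)+\eta_F\min\{e^2,1\}-O(d^{-1/4}e^2+w^2)
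\]
whenever $|p-p_*|\lesssim d^{-1/4}$ and the left side is defined.
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:scalar}.
\end{proof}

Define $Y=|s/d-a|+\big||t|^2/d-a_2\big|+d^{-3/4}$ and the typical event
\[
\T=\big\{Y\le d^{-1/4},\ \max\nolimits_jt_j\le d^{1/8}\big\}.
\]
On $\T$ we have $|p_j-p_*|\lesssim Y$ and $|p_j-p_l|\lesssim d^{-3/4}$, and therefore $F(0,p_j)\lesssim Y^2$. By Lemma~\ref{lem:iid}, all fixed moments of $\sqrt d\,Y$ and of $t_j$ are bounded under $\nu_0$. Markov's inequality and Lemma~\ref{lem:scalar}(c) then give, for $\nu=\nu_0$,
\begin{equation}\label{eq:typical}
\nu(\T^c)\lesssim d^{-20},\qquad\|F(0,p_j)\|_{L^2(\nu)}\lesssim1/d .
\end{equation}
By Jensen's inequality and Lemma~\ref{lem:scalar}(b), at $B=0$ we have $|\EE_0\tilde b(c_j)|\lesssim d^{-1/2}$. Consequently
\begin{equation}\label{eq:R0}
R(0)=(1+o(1))\,d\,\psi(c_*).
\end{equation}

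\subsection{Localization of Near-Minimizers}

\begin{lemma}\label{lem:coercive}
Let $B$ be feasible and let $\mathcal E=\EE_B|\Pi\eps|^2+m^\top Cm$. If $\EE_Bs\gtrsim d$ and $\mathcal E\lesssim1$, then $\delta^2\lesssim\mathcal E$.
\end{lemma}
\begin{proof}
By (F4), there is a value $s\gtrsim d$ at which $\EE_B[\,|\Pi\eps|^2\mid s]\le3\mathcal E$. Condition both $\nu_B$ and $\nu_0$ on this value. On the slice, the gradient of the logarithm of their density ratio is $-\Pi\eps/(1+\lambda)$. By (F2), their relative entropy is $O(1)$.

The event $|\Pi\eps|^2\le6\mathcal E$ has probability at least $1/2$ under the first conditional measure. By (F3), it has probability $\gtrsim1$ under the second. Hence (F1) and exchangeability give
\[
\mathcal E\gtrsim\EE_0\big[\,|\Pi Bt|^2\mid s\big]=\sigma^2\|\Pi B\Pi\|_F^2+(s/d)^2|\Pi B\one|^2,\qquad\sigma^2=\tfrac12\EE_0[(t_1-t_2)^2\mid s].
\]
Given $t_3,\dots,t_d$ and $y=t_1+t_2$, the difference $t_1-t_2$ is a centered normal variable of variance $2+2\lambda$ conditioned to lie in $[-y,y]$. By (F4), $y\ge2s/d$ with probability at least $1/e$. Thus $\sigma\gtrsim1$, and $\|\Pi B\Pi\|_F^2+|\Pi B\one|^2\lesssim\mathcal E$.

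It remains to bound $S$. Since $C\succeq0$ and $\|\Pi C\Pi\|\lesssim1$, we have $|\Pi Cm|^2\le\|\Pi C\Pi\|\,m^\top Cm\lesssim\mathcal E$. Also $|\Pi Bm|^2\le\mathcal E$. Hence $\Pi m=\Pi Cm-\Pi Bm$ satisfies $|\Pi m|^2\lesssim\mathcal E$. Writing $(\EE_Bs/d)\one=m-\Pi m$, we obtain
\[
S\lesssim m^\top Cm+(\Pi m)^\top C(\Pi m)\lesssim\mathcal E .
\]
The claim follows from $|B\one|^2=|\Pi B\one|^2+S^2/d$ and $\|B\|_F^2\le\|\Pi B\Pi\|_F^2+2|B\one|^2/d$.
\end{proof}

We call a feasible $B$ a \emph{near-minimizer} if $R(B)\le R(0)+\psi(c_*)$.

\begin{lemma}\label{lem:apriori}
Every near-minimizer satisfies $\EE_Bs\gtrsim d$, $\mathcal E\lesssim1$, $\delta\lesssim1$ and $\KL(\nu_B\|\nu_0)\lesssim1$.
\end{lemma}
\begin{proof}
Theorem~\ref{thm:rankone}, Lemma~\ref{lem:scalar}(a) and \eqref{eq:typical} give
\[
m^\top Cm+\sum_j\EE_B\Lambda(c_j)+\sum_j\chi_j\EE_B\Gamma(c_j)\lesssim1 .
\]
We have $\alpha_j=\EE_B\tilde b(c_j)+O(d^{-1/2})$. Jensen's inequality and Lemma~\ref{lem:scalar}(b) therefore give $\sum_j\alpha_j^2\lesssim1$.

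If $\chi_j<1/2$, then $\gamma\alpha_j>1/2$. This happens for $O(1)$ indices, and only if $\gamma\gtrsim1$. For such an index, Lemma~\ref{lem:product} gives $\mu_j\le2\bar\mu$, so \eqref{eq:dev} gives $\EE_B\Gamma(c_j)\lesssim1$. Hence $\sum_j\EE_B\Gamma(c_j)\lesssim1$. Using \eqref{eq:dev} again, we find $\sum_j(\mu_j/\bar\mu-1)^2\lesssim1$. It follows that $m_j\lesssim1$ for all $j$ and that $\EE_Bs\gtrsim d$.

Let $Z=t^\top Gt=(1+\lambda)|g|^2$ and $\xi_j=(c_j-c_*)/\beta$. By Markov's inequality, (F1) and Lemma~\ref{lem:scalar}(b), with $\nu_B$-probability at least $1/2$ we have
\begin{equation}\label{eq:event}
\sum_j\xi_j^2\lesssim1,\qquad\sum_jt_j^4\lesssim d,\qquad Z\asymp n(1+\lambda).
\end{equation}
We bound $|\Pi\eps|$ on this event. Put $r_j=c_j\sqrt{1+q}$ and $r_*=c_*\sqrt{1+q}=\lambda/\sqrt{n(\lambda+p_*)}$. Then
\[
r_j=r_*+\frac{\xi_j}{\sqrt{n(1+\lambda)}},\qquad q-r_j^2=O(1/n),\qquad|r_j|/\sqrt Z=O(1/n).
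\]
With $Z_j=(t^j)^\top Gt^j$, formula \eqref{eq:cj} reads $q(s-t_j)+\eps_j=r_j\sqrt{Z_j}$. Moreover,
\[
Z=\big(\sqrt{Z_j}+r_jt_j\big)^2+(1+q-r_j^2)\,t_j^2 .
\]
The expression in the first parentheses is large in absolute value and at least $-O(d^{-1/4})$, so it is positive. Solving for $\sqrt{Z_j}$ gives
\[
\eps_j+qs=r_j\sqrt{Z-(1+q-r_j^2)t_j^2}+(q-r_j^2)t_j=r_*\sqrt Z+O\Big(|\xi_j|+\frac{t_j+t_j^2}n\Big).
\]
The projection $\Pi$ removes the terms $qs$ and $r_*\sqrt Z$. Thus $|\Pi\eps|\lesssim1$ on the event \eqref{eq:event}, and (F1) gives $\mathcal E\lesssim1$. Lemma~\ref{lem:coercive} now gives $\delta\lesssim1$. Finally, by (F2),
\[
\KL(\nu_B\|\nu_0)\le\EE_B|\eps|^2\le\EE_B|\Pi\eps|^2+|B\one|^2\,\EE_B|t|^2/d\lesssim1 .\qedhere
\]
\end{proof}

\subsection{Second-Order Comparison}

We need one elementary moment bound. If the pairs $(y_i,z_i)$, $1\le i\le d$, are exchangeable, then
\begin{equation}\label{eq:exch}
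\EE(y^\top Bz)^2\lesssim\big(\|B\|_F^2+|B\one|^2+S^2\big)\,\|y_1\|_{L^4}^2\|z_1\|_{L^4}^2 .
\end{equation}
To see this, expand the square and group the terms $B_{ij}B_{kl}\,\EE y_iz_jy_kz_l$ according to which indices coincide. The expectation is constant on each group. The coefficients in a group add up to $\|B\|_F^2$, to $|B\one|^2-\|B\|_F^2$, or to $S^2-4|B\one|^2+2\|B\|_F^2$. H\"older's inequality gives \eqref{eq:exch}.

For a function $f$ of $t$, write $\|f\|_k=\sup_{0\le\tau\le1}\|f\|_{L^k(\nu_{\tau B})}$.

\begin{lemma}\label{lem:moments}
Let $B$ be a near-minimizer. Then \eqref{eq:typical} holds for every $\nu_{\tau B}$ with $0\le\tau\le1$. Each of $|\eps|$, $\one^\top\eps$ and $Q$ has $\|\cdot\|_k\lesssim\delta$ for fixed $k$. Moreover, $\EE_0e^{-W}\asymp1$, $\sum_j(\chi_j-1)^2\lesssim\delta^2$, and
\begin{equation}\label{eq:transfer}
|\EE_Bf-\EE_0f|\lesssim\delta\,\|f\|_2\qquad\text{for every function }f .
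\end{equation}
\end{lemma}
\begin{proof}
The measure $\nu_{\tau B}$ is log-concave and has density proportional to $e^{-\tau W}$ with respect to $\nu_0$. Its relative entropy increases with $\tau$, so it is $O(1)$ by Lemma~\ref{lem:apriori}. Let $f$ be a polynomial of degree at most two. By Chebyshev's inequality and (F3), we have $|f|\lesssim\|f\|_{L^2(\pi)}$ with $\nu_{\tau B}$-probability at least $1/2$. Hence (F1) gives
\[
\|f\|_k\lesssim\|f\|_{L^2(\pi)} .
\]
This proves \eqref{eq:typical} for $\nu_{\tau B}$. It also proves the moment bounds, when applied to each $\eps_j$, to $\one^\top\eps$, and, using \eqref{eq:exch}, to $Q$.

The derivatives in $\tau$ of $\EE_{\tau B}f$ and of $\log\EE_0e^{-\tau W}$ are $-\Cov_{\tau B}(f,W)$ and $-\EE_{\tau B}W$. This gives \eqref{eq:transfer} and $\EE_0e^{-W}\asymp1$.

Applying \eqref{eq:transfer} to $f=y^\top(t-a\one)$ for unit vectors $y$ gives $|m-\EE_0t|\lesssim\delta$. Also $|Bm|\lesssim\delta$. Thus $Gm$ is within $O((1+\lambda)\delta)$ of the vector $(\Ib+qJ)\EE_0t$, whose entries are $\asymp1+\lambda$. Therefore
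\[
\sum_j(\chi_j-1)^2\le\sum_j(b_j/\bar b-1)^2\lesssim\delta^2 .\qedhere
\]
\end{proof}

For symmetric functions, the next lemma improves \eqref{eq:transfer} from $O(\delta)$ to $o(\delta^2)$ in the direction that we need.

\begin{lemma}\label{lem:symmetric}
Let $B$ be a near-minimizer. If $f\ge0$ is invariant under permutations of the coordinates and $\EE_0f^2\lesssim1$, then $\EE_Bf\ge\EE_0f-o(\delta^2)$.
\end{lemma}
\begin{proof}
Let $\rho(x)=e^{-x}-1+x$. This function is convex, and $0\le\rho(x)\le x^2(1+e^{-x})$. We have
\[
\EE_Bf-\EE_0f=\frac{\Cov_0(f,\rho(W))-\Cov_0(f,W)}{\EE_0e^{-W}} .
\]
By symmetry, the second covariance is unchanged if $B$ is replaced by its average $S(J-\Ib)/(dn)$ over all permutations. The standard deviation of $s^2-|t|^2$ under $\nu_0$ is $O(d^{3/2})$. Hence this covariance is $O(Sd^{-1/2})=o(\delta^2)$.

For the first covariance, draw two independent samples from $\nu_0$. Call the first one $t$. Permute the second one so that its entries are ranked in the same order as those of $t$, and call the result $t'$. The ranks of $t$ are uniform and independent of its order statistics. Hence $t'$ has law $\nu_0$ and is independent of $f(t)$. The pairs $(t_i,t_i')$ are exchangeable.

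The average $d^{-1}\sum_i|t_i-t_i'|$ is the $L^1$ distance between the two empirical distribution functions. By Lemma~\ref{lem:iid},
\[
\EE|t_1-t_1'|\lesssim d^{-1/2}\int_0^\infty\sqrt{\pi(t_1>y)}\,dy\lesssim d^{-1/2}.
\]
Since seventh moments are bounded, the Cauchy--Schwarz inequality gives $\EE|t_1-t_1'|^4\lesssim d^{-1/4}$. Let $W'=W(t')$. Applying \eqref{eq:exch} to $t-t'$ and $t+t'$ gives $\|W-W'\|_{L^2}\lesssim d^{-1/16}\delta$.

Put $D=\max\{\rho(W')-\rho(W),0\}\le\rho(W')$. Lemma~\ref{lem:moments} gives $\EE_0\rho(W)\lesssim\delta^2$ and $\EE_0W^2\rho(W)\lesssim\delta^2$. If $|W'|\le L$, convexity gives $D\le e^L|W'||W-W'|$. Choosing $L=(\log d)/32$, we obtain
\[
\EE D\lesssim L^{-2}\delta^2+e^Ld^{-1/16}\delta^2=o(\delta^2).
\]
Using the independence of $f(t)$ and $W'$ twice, we conclude that
\[
-\Cov_0(f,\rho(W))=\EE\big[f(t)\big(\rho(W')-\rho(W)\big)\big]\le\EE[f(t)D]
\le\big(\EE_0f^2\cdot\EE_0\rho(W)\cdot\EE D\big)^{1/2}=o(\delta^2).\qedhere
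\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:R0}, it suffices to show that $R(B)-R(0)\gtrsim\psi(c_*)\delta^2$ for every near-minimizer. For $F\in\{\Lambda,\Gamma\}$, define
\[
L_j=\nabla F(0,p_j)\cdot(e_j,w_j),\qquad D_j^F=\EE_B\big[F(0,p_j)+L_j\big]-\EE_0F(0,p_j).
\]

\emph{The gain.} On $\T$ we have $|e_j|\asymp|\eps_j|$ and $|w_j|\lesssim(|Q|+t_j|\eps_j|)/d$. By Lemma~\ref{lem:moments}, the error terms in Lemma~\ref{lem:scalar}(d) have total expectation $o(\delta^2)$ on $\T$. Off $\T$ we use
\[
F(e_j,p_j+w_j)\ge F(0,p_j)+L_j-O(d^2)(e_j^2+w_j^2).
\]
This follows from Lemma~\ref{lem:scalar}(c), by Taylor's formula when $|e_j|,|w_j|\le1/4$ and from $F\ge0$ otherwise. Since $|e_j|,|w_j|\le d\delta$ and $\nu_B(\T^c)\lesssim d^{-20}$, these errors also total $o(\delta^2)$.

By (F1), we have $\eps_j^2\gtrsim\EE_B\eps_j^2$ with probability at least $1/2$. Also $\EE_B\eps_j^2\lesssim1$. Hence the expectation of $\min\{e_j^2,1\}$ over $\T$ is $\gtrsim\EE_B\eps_j^2$. Inserting these bounds in Theorem~\ref{thm:rankone} gives, for an absolute constant $\eta>0$,
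\begin{equation}\label{eq:final}
\frac{R(B)-R(0)}{\psi(c_*)}\ge\eta\,\mathcal E+\sum_jD_j^\Lambda+\kappa\sum_jD_j^\Gamma+\kappa\sum_j(\chi_j-1)D_j^\Gamma-o(\delta^2).
\end{equation}
Lemmas~\ref{lem:coercive} and~\ref{lem:apriori} give $\mathcal E\gtrsim\delta^2$. We show that each of the three sums is at least $-o(\delta^2)$.

\emph{The first two sums.} By \eqref{eq:typical}, Lemma~\ref{lem:symmetric} applies to $f=\sum_jF(0,p_j)$. It remains to bound $\EE_BL$, where $L=\sum_jL_j$.

On $\T$, Lemma~\ref{lem:scalar}(c) gives $|\nabla F(0,p_j)|\lesssim d^{-1/4}$. It also shows that the coefficients $n\,\partial_eF(0,p_j)/(s-t_j)$ differ from one another by $O(d^{-3/4})$. Therefore
\begin{equation}\label{eq:L}
|L|\lesssim d^{-1/4}\big(|\one^\top\eps|+|\eps|+|Q|\big)\ \text{ on }\T,\qquad|L|\lesssim d^4\max_{i,l}|B_{il}|\ \text{ off }\T .
\end{equation}
Thus $\|L\|_2=o(\delta)$, and \eqref{eq:transfer} gives $\EE_BL=\EE_0L+o(\delta^2)$.

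The quantity $\EE_0L$ is linear in $B$ and invariant under permutations. It thus equals $S/(dn)$ times its value at $J-\Ib$. The bound \eqref{eq:L} holds for every symmetric matrix with zero diagonal, so that value is $O(d^{7/4})$. Hence $\EE_0L=O(d^{-1/4}S)=o(\delta^2)$.

\emph{The third sum.} By \eqref{eq:typical} and \eqref{eq:transfer}, we have $D_j^\Gamma=\EE_BL_j+O(\delta/d)$. On $\T$ we have $|L_j|\lesssim d^{-1/4}(|e_j|+|w_j|)$, and off $\T$ we have $|L_j|\lesssim d^3\delta$. Hence $\sum_j(D_j^\Gamma)^2=o(\delta^2)$. Lemma~\ref{lem:moments} and the Cauchy--Schwarz inequality show that the third sum is $o(\delta^2)$.

The right side of \eqref{eq:final} is therefore $\gtrsim\delta^2$ for all large $d$, uniformly in $\lambda$.
\end{proof}

\section{Application to Coverings and Polytopes}\label{sec:app}

We now return to the conjecture. We may assume that $d_0\ge5$.

\begin{theorem}\label{thm:cover}
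Let $d\ge d_0$, and suppose that $N$ caps of radius $\varphi<\pi/2$ cover $S^{d-1}$. If $N\ge2d$, or if Assumption~\ref{assum} holds, then $N\ge N_d(\varphi)$. Equality holds only if $\cos\varphi=1/\sqrt d$ and the centers are the vertices of a regular cross-polytope.
\end{theorem}
\begin{proof}
Suppose that Assumption~\ref{assum} fails, so that $N\ge2d$. The Gram matrix of the regular simplex then has negative off-diagonal entries. Changing the sign of one coordinate of a positive vector therefore decreases the integrand in \eqref{eq:R}. Hence $N_d(\varphi)<2d\le N$.

Under Assumption~\ref{assum}, the bound follows from Theorems~\ref{thm:reform} and~\ref{thm:main}. Equality forces every simplex of the triangulation to be regular with circumradius $\varphi$. Their common dihedral angle has the form $2\pi/k$ with an integer $k$, and its cosine is $q/(1+\lambda)\in[0,1/n)$. Since $\cos(2\pi/5)>1/4$, we get $k=4$ and $q=0$. The simplices are then the orthants of one orthonormal basis.
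\end{proof}

For dimensions below $d_0$, a perturbation of the argument in \cite{cfr} handles small caps.

\begin{proposition}\label{prop:small}
For every $d\ge3$ there is $\varphi_d>0$ such that \eqref{eq:SB} holds for all $\varphi\le\varphi_d$.
\end{proposition}
\begin{proof}
See Appendix~\ref{app:small}.
\end{proof}

\begin{corollary}
There are at most finitely many pairs $(d,N)$ with $N\ge2d$ for which some covering of $S^{d-1}$ by $N$ equal caps violates \eqref{eq:SB}.
\end{corollary}
\begin{proof}
A violation requires $d<d_0$, $\varphi_d\le\varphi\le\arccos(1/\sqrt d)$ and $N<N_d(\varphi)$. The continuous function $N_d$ is bounded on this interval.
\end{proof}

The theorem also limits how tightly any ellipsoid, including those computed in \cite{mh}, can round a polytope with a given number of facets.

\begin{corollary}
Let $d\ge d_0$ and $1<\omega\le\sqrt d$. Let $E\subset\RR^d$ be an ellipsoid centered at the origin. Every polytope that contains $E$ and is contained in $\omega E$ has at least $N_d(\arccos(1/\omega))$ facets.
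\end{corollary}
\begin{proof}
After a linear map, $E$ is the unit ball. Move each facet hyperplane inward until it touches $E$. The resulting polytope still lies in $\omega E$, so the caps of radius $\arccos(1/\omega)$ at the unit normals cover the sphere. Apply Theorem~\ref{thm:cover}.
\end{proof}

\section{Conclusions}\label{sec:conc}

We have proved the spherical simplex bound for all coverings by at least $2d$ caps in all sufficiently large dimensions. One completely positive matrix per simplex, formed from its centroid, gives a bound that is tight enough to confine any near-minimizer to a neighborhood of the regular simplex. A second-order comparison in that neighborhood gives the exact bound.

Two questions are not answered here. The first is whether Theorem~\ref{thm:main} holds in every dimension. Theorem~\ref{thm:rankone} has no restriction on $d$, so one needs a nonasymptotic replacement for Section~\ref{sec:high}. The second is whether the method extends to radii beyond Assumption~\ref{assum}, where the lower bound in Lemma~\ref{lem:product} can fail.

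\begin{thebibliography}{99}

\bibitem{be} D.~Bakry and M.~\'Emery. Diffusions hypercontractives. In \emph{S\'eminaire de Probabilit\'es XIX}, pages 177--206. Springer, 1985.

\bibitem{bl} S.~G. Bobkov and M.~Ledoux. From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. \emph{Geometric and Functional Analysis}, 10:1028--1052, 2000.

\bibitem{borodachov} S.~Borodachov. Optimal antipodal configuration of $2d$ points on a sphere in $\RR^d$ for covering. arXiv:2210.12472, 2022.

\bibitem{packing} K.~B\"or\"oczky. Packing of spheres in spaces of constant curvature. \emph{Acta Mathematica Academiae Scientiarum Hungaricae}, 32:243--261, 1978.

\bibitem{boroczky} K.~B\"or\"oczky, Jr. \emph{Finite Packing and Covering}. Cambridge University Press, 2004.

\bibitem{bw} K.~B\"or\"oczky, Jr. and G.~Wintsche. Covering the sphere by equal spherical balls. In \emph{Discrete and Computational Geometry: The Goodman--Pollack Festschrift}, pages 235--251. Springer, 2003.

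\bibitem{cw} A.~Carbery and J.~Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\RR^n$. \emph{Mathematical Research Letters}, 8:233--248, 2001.

\bibitem{cfr} H.~S.~M. Coxeter, L.~Few, and C.~A. Rogers. Covering space with equal spheres. \emph{Mathematika}, 6:147--157, 1959.

\bibitem{dalla} L.~Dalla, D.~G. Larman, P.~Mani-Levitska, and C.~Zong. The blocking numbers of convex bodies. \emph{Discrete \& Computational Geometry}, 24:267--277, 2000.

\bibitem{fejestoth} L.~Fejes T\'oth. \emph{Regular Figures}. Pergamon Press, 1964.

\bibitem{jones} C.~Jones and M.~McPartlon. Spherical discrepancy minimization and algorithmic lower bounds for covering the sphere. arXiv:1907.05515, 2019.

\bibitem{larsen} P.~M. Larsen and S.~Schmidt. Improved orientation sampling for indexing diffraction patterns of polycrystalline materials. arXiv:1707.09045, 2017.

\bibitem{mh} A.~Mittal and G.~A. Hanasusanto. Finding minimum volume circumscribing ellipsoids using generalized copositive programming. arXiv:1807.07507, 2018.

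\bibitem{mulgund} A.~Mulgund. Stochastic domination of Gaussian maxima by the regular simplex. arXiv:2609.28452, 2026.

\bibitem{capconj} \emph{A proof and some consequences of the spherical cap conjecture}. arXiv:2612.06442, 2026.

\end{thebibliography}

\appendix

\section{One-Variable Estimates}\label{app:scalar}

We regard $I$ as a function of $c$, so that $I=\int_c^1(1-x^2)^{(n-2)/2}dx$. Primes denote derivatives in $c$.

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
We have $b=(1-c^2)^{n/2}/(nI)>\max\{c,0\}$. Define $h=-I'/I=nb/(1-c^2)$ and
\[
k(c)=(1-c^2)^{-d/2}\int_c^1(1-x^2)^{d/2-1}dx=\int_0^\infty(\cosh\tau+c\sinh\tau)^{-d}\,d\tau .
\]
The second formula comes from the substitution $x=\tanh(\tau+\operatorname{artanh}c)$. It shows that $k$ is decreasing and convex. Differentiating the definitions gives
\begin{equation}\label{eq:odes}
\psi'=h\psi,\qquad b'=h(b-c),\qquad\mu'=-h(k-\mu).
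\end{equation}
Hence $(I(b-c))'=-I$ and $(I(k-\mu))'=Ik'$. Both products vanish at $c=1$, so
\[
\frac{d\psi}{db}=\frac{\psi I}{\int_c^1I},\qquad H:=-\frac{d\mu}{db}=\frac{\int_c^1(-k')\,I}{\int_c^1I}.
\]
Since $\psi I$ is constant, the first expression is positive and increasing. The second is a weighted average over $[c,1]$ of the positive decreasing function $-k'$. It is therefore positive and decreasing.
\end{proof}

The same computation gives $\mu\le k$ and
\begin{equation}\label{eq:second}
0<H\le-k',\qquad H'=\frac{H+k'}{b-c},\qquad\frac{d^2\psi}{db^2}=\frac{\psi}{(b-c)^2\,b'} .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:scalar}]
Let $\ell=(1+\lambda)\beta\le1$, and note that $\beta\le n^{-1/2}$ and $c_*+n^{-1/2}\asymp\ell$. Since $\EE_0t_1\asymp1$, we have $\bar\mu\asymp1/(d\ell)$. Lemma~\ref{lem:product} then gives $\bar b\asymp\ell$ and $\gamma\asymp1/(1+\lambda)$. From \eqref{eq:cj},
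\begin{equation}\label{eq:xi}
\xi=\sqrt{1+\lambda}\left(\frac{\lambda+e}{\sqrt{\lambda+v}}-\frac\lambda{\sqrt{\lambda+p_*}}\right),\qquad
1-c^2=\frac{\lambda(n+v-2e)+nv-e^2}{(n+\lambda)(\lambda+v)} .
\end{equation}
On the rectangle in (c), the first two derivatives of $\xi$ in $(e,v)$ are $O(1)$, and $-O(d)\le\xi\le O(1)$. Both on this rectangle and for $|\xi|\le1$, we have
\begin{equation}\label{eq:range}
-n^{-1/2}\le c\le c_*+O(\beta),\qquad1-c^2\asymp n/(n+\lambda).
\end{equation}

We first collect estimates valid under \eqref{eq:range}. Applying (F4) to the density proportional to $(1-x^2)^{(n-2)/2}$ on $[c,1]$ gives $b'\le1$ for all $c$, and $b'\ge1/2$ for all $c\ge0$. The first bound implies $nb(b-c)\le1$. Also $b(-n^{-1/2})\gtrsim n^{-1/2}$, since $I\lesssim n^{-1/2}$. With $c_+=\max\{c,0\}$, we obtain
\[
b\asymp c_++n^{-1/2}\lesssim\ell,\qquad\beta h\asymp b/\ell,\qquad b'\asymp1,\qquad b-c\asymp1/h .
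\]
Here, for $c<0$, we used $b'\ge nb^2$. Since $h'=h^2-(n-2)ch/(1-c^2)$, we have $|h'|\lesssim h^2$ and $|b''|\lesssim h$.

For $c\ge0$, the quantity $\cosh\tau+c\sinh\tau$ is at least $\max\{e^{c\tau},\cosh\tau\}$. For $-n^{-1/2}\le c<0$, it is at least $e^{2c\tau}\cosh\tau$. Therefore
\[
|k'|\lesssim d\int_0^\infty\tau(\cosh\tau+c\sinh\tau)^{-d}\,d\tau\lesssim\frac d{(dc_++\sqrt d)^2}\asymp\frac1{db^2} .
\]
By \eqref{eq:odes} and \eqref{eq:second}, the first two derivatives in $\xi$ of $\psi/\psi(c_*)$ and of $\tilde b$ are $O(1)$. Those of $\mu/(\gamma\bar\mu)$ are $O(\ell^2/b^2)=O(d)$. For $|\xi|\le1$ we have $b\asymp\ell$. There all these derivatives are $O(1)$, and
\begin{equation}\label{eq:strong}
d\tilde b/d\xi\asymp1,\qquad d^2\Lambda/d\tilde b^2\asymp1 .
\end{equation}
Since $\kappa_1=\beta/(b(c_*)-c_*)$ and $\kappa_2=H(c_*)\,\bar b/\bar\mu$, parts (a) and (c) follow.

For (b), the two lower bounds follow from \eqref{eq:strong} and convexity. Suppose that $\Lambda+\Gamma\lesssim1$, so that $|\tilde b|\lesssim1$. If $c\ge0$, then $|\xi|\le2|\tilde b|$. If $c<0$, then $\lambda\asymp c_*/\beta\le2|\tilde b|\lesssim1$, so $\beta$ and $\bar\mu$ are both $\asymp d^{-1/2}$. Since $\mu(c_*)\le k(0)\lesssim d^{-1/2}$ and $\Gamma\lesssim1$, we get $\mu(c)\lesssim d^{-1/2}$. On the other hand, $\mu=b-\cot\Theta\cdot\EE\sin\theta$, where the average is over a cap larger than a hemisphere. This average is at least $\EE\sin^2\theta\ge1-2/d$. Hence $|c|\le2\mu(c)\lesssim\beta$, and $|\xi|\lesssim1$.

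For (d), let $\xi$ and $\xi_0$ correspond to $(e,p+w)$ and $(0,p)$, so that $|\xi_0|\lesssim d^{-1/4}$. Fix a small absolute constant $\eta$. By \eqref{eq:xi},
\begin{equation}\label{eq:exi}
|e|\lesssim|\xi-\xi_0|+|w|\qquad\text{if }|w|\le\eta .
\end{equation}
Suppose first that $|e|,|w|\le\eta$, so that $|\xi|\le1$. As a function of $\tilde b$, the function $F$ lies above its tangent at $\xi_0$. For $F=\Lambda$, the excess is $\gtrsim(\xi-\xi_0)^2$ by \eqref{eq:strong}. The tangent has slope $O(d^{-1/4})$, and the increment of $\tilde b$ differs from its linearization in $(e,w)$ by $O(e^2+w^2)$. Together with \eqref{eq:exi}, this proves (d) in the first case.

Suppose next that $\max\{|e|,|w|\}>\eta$. Then $F(0,p)$ and the linear term are both $O(d^{-1/4}(e^2+w^2))$. If $|w|>\eta$ or $F=\Gamma$, the claim follows from $F\ge0$. Otherwise it follows from $\Lambda\gtrsim\min\{\xi^2,1\}$ and \eqref{eq:exi}.
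\end{proof}

\section{Small Caps in Fixed Dimension}\label{app:small}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
In this proof, constants may depend on $d$. Consider a feasible simplex with $q$ large, and let $r$ be the mean off-diagonal entry of $U^\top U$. Since $\one^\top C\one\ge0$, we have $q/(1+q)\le r<1$. Write
\[
U^\top U=r\big(J+\tau(\Ib+A)\big),\qquad\tau=(1-r)/r\le1/q .
\]
The matrix $A$ has zero diagonal, and its entries are at most one and add up to zero. Hence $A$ is bounded.

Let $\Sigma$ be the standard simplex, let $\Sigma_j$ be its facet $y_j=0$, and put $z=y^\top(\Ib+A)y$. In the $j$-th numerator of \eqref{eq:R}, integrate out $t_j$. Then integrate out the radial variable in every integral. Up to a constant, the ratio becomes $\tau^{-n/2}(1+\tau)^{(n-1)/2}\Phi(A)/\Psi(A)$, where
\[
\Phi(A)=\sum_j\int_{\Sigma_j}\big(1+(1+\tau)z-2(Ay)_j-\tau(Ay)_j^2\big)^{-n/2}dy,\qquad
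\Psi(A)=\int_\Sigma(1+\tau z)^{-d/2}dy .
\]
Dropping the term $-\tau(Ay)_j^2$ can only decrease $\Phi$. Now expand both integrands about $A=0$. The linear terms integrate to zero by symmetry. Thus $\Psi(A)\le\Psi(0)+O(\tau^2\|A\|_F^2)$.

The function $x^{-n/2}$ is strongly convex on bounded subintervals of $(0,\infty)$. The quadratic polynomial $(1+\tau)y^\top Ay-2(Ay)_j$ takes the value $-2A_{ij}$ at the $i$-th vertex of $\Sigma_j$. By equivalence of norms on quadratic polynomials, $\Phi(A)-\Phi(0)\gtrsim\|A\|_F^2$.

For small $\tau$, the ratio is therefore smallest at $A=0$. Its value there is $\tau^{-n/2}$ times a function of $\tau$ that is smooth and positive near zero, so it decreases in $\tau$ for small $\tau$. Since $\tau\le1/q$, the ratio is at least $R(0)$. Theorem~\ref{thm:reform} completes the proof.
\end{proof}

\end{document}
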